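\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\title[Heegner points of arbitrary conductor]{The rank of the Heegner points of arbitrary conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{{\mathbf C}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\bM}{{\mathbf M}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
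\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
Let $A$ be an elliptic curve over $\Q$ parametrized by a modular or Shimura curve, and fix a CM point on that curve. We prove that for every $c$ prime to a fixed integer, the associated Heegner points of conductor dividing $c$ generate a group of rank $c^{1+o(1)}$. The exponent is optimal. Under the generalized Heegner hypothesis it follows that $A$ has rank $c^{1+o(1)}$ over the ring class field of conductor $c$, and that $c^{1+o(1)}$ of the corresponding twisted $L$-functions have a simple central zero. We deduce this from local congruences between Heegner points and Taylor coefficients of modular forms, combined with the product formula.
\end{abstract}

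\maketitle

\section{Introduction}

A modular parametrization of an elliptic curve $A$ produces points of $A$ over ring class fields. Buium and Poonen \cite{BP} asked for the structure of the group of relations among these points. They showed that it is large, because of the Hecke relations, and yet that a subgroup of finite rank contains only finitely many of the points. We determine, up to a factor $c^{o(1)}$, how many independent points there are among those of conductor dividing $c$ in a given CM isogeny class.

\subsection{Modular curves}

Let $\Phi\colon X_0(N)\to A$ be a non-constant morphism over $\Q$, and let $K$ be an imaginary quadratic field in which all primes dividing $N$ split. The Heegner points of conductor $c$ are defined over the ring class field $K[c]$, which has degree $c^{1+o(1)}$. For $c$ prime to $N$, every twist $L(A/K,\chi,s)$ by a character $\chi$ of $\Gal(K[c]/K)$ has root number $-1$. One therefore expects the Heegner points in $A(K[c])$ to generate a group whose rank is about the degree of $K[c]$.

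We prove that this rank is at least $c^{1-\epsilon}$ for \emph{every} large $c$ prime to $2N\disc K$. There is no average over $c$ and no other condition on its factorization.

In analytic terms, we have a family of about $c$ functions of conductor about $c^4$. A first moment gives $c^{1-\epsilon}$ non-vanishing derivatives in such a family if one assumes the Lindel\"of hypothesis. Combined with subconvexity, it gives only a small power. Our proof estimates no $L$-value. It uses qualitative equidistribution theorems and $p$-adic arguments.

\subsection{Shimura curves}\label{S:Shimura}

Write $N=N^+N^-$, where $N^-$ is a product of an even number of distinct primes not dividing $N^+$. Let $S/\Q$ be the complete Shimura curve attached to an Eichler order of level $N^+$ in the quaternion algebra of discriminant $N^-$. For $N^-=1$ it is $X_0(N)$.

We treat the two cases together. A non-cuspidal point of $S$ is represented by an elliptic curve or a false elliptic curve $E$ with level structure. Endomorphisms and deformations of $E$ respect all of this structure. In the quaternionic case, for $c$ prime to $N$, we write $E[c]$ for the half of the $c$-torsion cut out by a fixed idempotent. Then $E[c]\simeq(\Z/c\Z)^2$, and each subgroup $C\subset E[c]$ defines an isogeny $E\to E/C$.

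\subsection{Previous work}

Nekov\'a\v r and Schappacher \cite{NS} proved that only finitely many Heegner points are torsion. By \cite{BP} and its strengthening by Pila and Tsimerman \cite{PT}, the rank of $n$ CM points tends to infinity with $n$. For $c$ a power of a fixed prime, our problem is a form of Mazur's conjecture, proved by Cornut and Vatsal \cite{Cornut,Vatsal,CV}. Their conclusion is sharper than ours in that case. X.~Zhang \cite{XZ} proves that certain sums of Heegner points are non-torsion as the prime varies.

When $K$ varies and $c=1$, Michel and Venkatesh \cite{MV} and Templier \cite{Templier} obtain a small power of the discriminant, under various hypotheses. Burungale and Tian \cite[Conjecture~1.1]{BT} conjecture the optimal exponent in that aspect. Our theorem is the analogue of their conjecture in the conductor aspect, for elliptic curves over $\Q$ with root number $-1$.

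Several earlier ideas enter the proof. Our local congruences are related to the reciprocity functions of \cite{BP}. They are finite-order versions of the $p$-adic Waldspurger formula of Bertolini, Darmon and Prasanna \cite{BDP}; see \cite{LZZ} for Shimura curves and \cite{AI} for non-split primes. We prove them directly because we need denominators controlled uniformly in $p$. Local resolvents are studied more precisely in \cite{BKO}. Congruences of another kind are used to propagate non-vanishing in \cite{KN}. The short Euler product in Lemma~\ref{L:arch} is borrowed from work on fractional moments \cite{RS,BB}.

\subsection{Structure of the paper}

Sections \ref{S:global} and \ref{S:local} state the global and the local results. Section~\ref{S:arch} proves two estimates at the complex places, and Section~\ref{S:localproofs} proves the local results. Section~\ref{S:final} combines them.

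\section{Detailed statement of the global results}\label{S:global}

\subsection{Ranks of Heegner points}

Fix $S$ as in Section~\ref{S:Shimura}, an elliptic curve $A/\Q$, and a non-constant morphism $\Phi\colon S\to A$ over $\Q$. Fix a CM point of $S$, represented by $E$. Then $\OO:=\End(E)$ is an order in an imaginary quadratic field $K$.

\begin{definition}
A positive integer $c$ is \emph{admissible} if it is prime to $2N\disc\OO$. Then $E[c]$ is free of rank one over $\OO/c\OO$. Choose generators compatibly for all $c$, and let $C_c\subset E[c]$ be the cyclic group spanned by the generator. Put
\[
G_c:=(\OO/c\OO)^\times/(\Z/c\Z)^\times,\qquad x_g:=E/gC_c\in S(\Qbar)\quad(g\in G_c).
\]
Let $r(c)$ be the rank of the group generated by the points $\Phi(x_g)$, $g\in G_c$.
\end{definition}

By the theory of complex multiplication, the $x_g$ are defined over a ring class field, and each permutation $x_g\mapsto x_{g'g}$ is induced by a Galois automorphism. Clearly $r(c)\le|G_c|=c^{1+o(1)}$.

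\begin{theorem}\label{T:main}
Let $\epsilon>0$. Every sufficiently large admissible $c$ has a divisor $d$ with $r(d)\ge c^{1-\epsilon}$.
\end{theorem}

For these orbits we get a bound linear in the rank in the finiteness theorem of \cite{BP}.

\begin{corollary}\label{C:linear}
Let $\epsilon>0$. Every sufficiently large admissible $c$ has a divisor $d\ge c^{1-\epsilon}$ such that for every subgroup $\Gamma\le A(\Qbar)$,
\[
\#\{g\in G_d:\Phi(x_g)\in\Gamma\}\le c^{\epsilon}\rank\Gamma .
\]
\end{corollary}

\subsection{Mordell--Weil groups and $L$-functions}

\begin{corollary}\label{C:L}
Let $A/\Q$ be an elliptic curve of conductor $N=N^+N^-$, with $N^\pm$ as above. Let $K$ be an imaginary quadratic field in which the primes dividing $N^+$ split and those dividing $N^-$ are inert. Let $c\to\infty$ through the integers prime to $2N\disc K$. Then:
\begin{enumerate}
\item $\rank A(K[c])=c^{1+o(1)}$.
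\item There are $c^{1+o(1)}$ characters $\chi$ of $\Gal(K[c]/K)$ with $\ord_{s=1}L(A/K,\chi,s)=1$.
\item If $A$ is not CM, then $c^{1+o(1)}$ of these characters satisfy $\dim(A(K[c])\otimes\C)^\chi=1$.
\end{enumerate}
\end{corollary}

\begin{remark}
This falls short of a full description of the relations among CM points. We do not obtain a positive proportion of the characters, and we do not show that one may take $d=c$. The field $K$ is fixed, so the conjecture of \cite{BT} is not addressed.
\end{remark}

\section{Detailed statement of the local results}\label{S:local}

\subsection{Conventions and notation}

Write $\omega(c)$ for the number of primes dividing $c$, $\rad c$ for their product, and $\varphi$ for Euler's function. A divisor $b$ of $c$ is \emph{unitary} if $(b,c/b)=1$. Fix an integer $J\ge2$. The indices $j,k$ satisfy $0\le j<J$ and $1\le k<J$. Implied constants, and the meaning of ``large'', may depend on $S,\Phi,E,J$.

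For an admissible prime $p$, let $\varepsilon_p=1$ or $-1$ according as $p$ is split or inert in $K$, and let $e_p=p-\varepsilon_p$. Then
\[
T_p:=(\OO\otimes\Z_p)^\times/\Z_p^\times=U_p\times\gamma^{\Z_p},
\]
where $U_p$ is cyclic of order $e_p$. Hence $G_c=U_c\times V_c$, where $U_c=\prod_{p\mid c}U_p$ and $V_c$ is cyclic of order $c/\rad c$. Characters take values in $\Qbar$. A character of $G_c$ is \emph{primitive} if it does not factor through $G_d$ for any proper divisor $d$ of $c$. Equivalently, it is faithful on $V_c$ and non-trivial on $U_p$ for each $p\,\|\,c$.

A \emph{place over $p$} is an embedding $v\colon\Qbar\to\C_p$. We also write $v$ for the valuation with $v(p)=1$. Let $R$ be the ring of integers of $\C_p$ and let $W=W(\overline\F_p)$. Extend the Frobenius $\phi$ of $W$ to an isometric automorphism of $\C_p$. Angle brackets denote averages over places or over complex embeddings. The product formula is
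\begin{equation}\label{E:product}
\sum_p\langle v(\beta)\rangle_{v\mid p}\log p=\langle\log|\beta|\rangle\qquad(\beta\in\Qbar^\times).
\end{equation}

Put $\psi(\alpha)=\alpha/\bar\alpha$ for $\alpha\in K^\times$. A place $v$ over an admissible $p$ turns $\psi$ into a character $T_p\to W^\times$. The element $u:=\psi(\gamma)$ satisfies $v(u-1)=1$, and $\psi|_{U_p}$ corresponds to a generator $\psi_v$ of $\widehat U_p$. We have $\psi_{v\sigma}=\sigma^{-1}\psi_v$ for $\sigma\in\Gal(\Qbar/K)$. Hence, for $0<|i|\le3J$,
\begin{equation}\label{E:freq}
\text{as $v$ varies over $p$, the character $\psi_v^i$ takes each value with frequency $O(1/\varphi(e_p))$.}
\end{equation}

\subsection{Taylor coefficients}

Let $L\supset K$ be a number field over which $E$ and its endomorphisms are defined. An isogeny of degree prime to $N$ identifies the deformations of its source and target in characteristic $0$. So the elements $\alpha\in\OO$ prime to $N$ act on the deformation ring $L[[w]]$ of $E$. We choose $w$, and the embedding $K\subset L$, so that $\alpha$ multiplies $w$ by $\psi(\alpha)$. This is possible because an automorphism whose multiplier is not a root of unity has a linearizing coordinate over $L$, unique up to scaling. Over $\C$, if $E$ corresponds to $z_0$ in the upper half plane, this coordinate is a multiple of $(z-z_0)/(z-\bar z_0)$, which linearizes every $\alpha$.

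Let $f$ be the pullback under $\Phi$ of a N\'eron differential of $A$. It is an eigenform for the Hecke operators at the primes $p\nmid N$, with eigenvalues $a_p$ satisfying $|a_p|\le2\sqrt p$. For $g\in G_c$, expand $f$ at $x_g$, and use $E\to E/gC_c$ to write the result as
\[
d\Big(\sum_{k\ge1}\theta_k(g)w^k\Big),\qquad\theta_k(g)\in\Qbar.
\]
For $\eta\in\widehat G_c$ put
\[
\Theta_k(\eta):=\sum_{g\in G_c}\eta(g)\theta_k(g),\qquad
\Theta_0(\eta):=\sum_{g\in G_c}\Phi(x_g)\otimes\eta(g)\in A(\Qbar)\otimes\Qbar .
\]
We call the subscript the \emph{weight}. Each $\sigma\in\Gal(\Qbar/L)$ permutes the groups $gC_c$ by a translation of $G_c$. Thus
\begin{equation}\label{E:galois}
\sigma\Theta_k(\eta)=(\text{a root of unity})\cdot\Theta_k(\sigma\eta).
\end{equation}

\begin{definition}
Let $n_j(c)$ be the maximum, over the faithful $\chi\in\widehat V_c$, of the number of $\eta\in\widehat U_c$ with $\Theta_j(\eta\chi)\ne0$. Define $n_j^*(c)$ in the same way, counting only primitive $\eta\chi$.
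\end{definition}

The set of characters with $\Theta_0\ne0$ is stable under $\Gal(\Qbar/\Q)$ and has $r(c)$ elements. So
\begin{equation}\label{E:rank}
r(c)\ge\varphi(|V_c|)\,n_0(c).
\end{equation}
We also use the matrix
\[
\bM_k(c,\chi):=\Big(\sum_{g\in V_c}\chi(g)\,\theta_k(g_1g_2^{-1}g)\Big)_{g_1,g_2\in U_c},
\]
whose eigenvalues are the $\Theta_k(\eta\chi)$, $\eta\in\widehat U_c$.

\subsection{Reciprocity at primes dividing the conductor}

Let $d=d'p^m$ be admissible, with $m\ge1$ and $p\nmid d'$, and let $v$ be a place over $p$. Put $\theta_0(g):=\log_A\Phi(x_g)\in\C_p$, using the $p$-adic logarithm of $A$. For $g'\in G_{d'}$ and $\eta\in\widehat G_{p^m}$ put
\[
\theta_j(g',\eta):=\sum_{g\in G_{p^m}}\eta(g)\theta_j(g'g),\qquad X_{j,\eta}:=u^j\eta(\gamma)^{-1}.
\]

\begin{definition}
Let $\eta\in\widehat G_{p^m}$, and assume $\eta$ primitive if $m\ge2$. A \emph{companion} of $(k,\eta)$ is a pair $(j,\eta')\ne(0,1)$ such that $\eta'=\eta\psi_v^{j-k}$ on $U_p$, with $\eta'$ primitive if $m\ge2$. Call $\eta$ \emph{exceptional} if $m=1$ and $\eta=\psi_v^i$ with $|i|\le3J$. Put
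\[
s_v(\eta):=\begin{cases}
m/2&\text{if $m\ge2$,}\\
b/e_p&\text{if $m=1$ and $\eta=\psi_v^{-\varepsilon_pb}$ is not exceptional, where $0\le b<e_p$,}\\
-2&\text{if $\eta$ is exceptional.}
\end{cases}
\]
\end{definition}

\begin{theorem}\label{T:local}
There are polynomials $\cL_{g'}\in R[X]$, for $g'\in G_{d'}$, and constants $\kappa_{j,\eta'}\in\C_p$ independent of $g'$, such that
\begin{equation}\label{E:interp}
\cL_{g'}(X_{j,\eta'})=\kappa_{j,\eta'}\,\theta_j(g',\eta')
\end{equation}
for all companions $(j,\eta')$ of $(k,\eta)$ with $j\le k$, and
\[
v(\kappa_{k,\eta})\le mk-s_v(\eta)+O(1/p).
\]
If $\eta$ is exceptional, the right side may be decreased by $1$. If $p$ is large and $\eta$ is not exceptional, one can arrange that \eqref{E:interp} holds for all companions.
\end{theorem}

Fix $j\ne k$. Unless the companion of weight $j$ has been excluded because it equals $(0,1)$, we have
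\begin{equation}\label{E:dist}
\sum_{\eta'}v(X_{k,\eta}-X_{j,\eta'})\ge m-\frac1{p-1}.
\end{equation}
Indeed, the term with $\eta'(\gamma)=\eta(\gamma)$ is at least $1$. For $m\ge2$ the other terms add up to the valuation $m-1-1/(p-1)$ of the different of $\Z_p[\zeta_{p^{m-1}}]$.

\subsection{Reciprocity at the other primes}

\begin{lemma}\label{L:integral}
There are constants $C_p$, zero for large $p$, such that $v(\theta_k(g))\ge-C_p$ whenever $v\mid p$, $g\in G_d$ and $p\nmid d$.
\end{lemma}

\begin{theorem}\label{T:aux}
Let $p$ be large, let $p\nmid d$, and let $v\mid p$. Put $\nu_j:=\psi_v^{j-\varepsilon_pk}$, and write $\eta^\flat:=\phi^{-1}\circ\eta$ for any character $\eta$.
\begin{enumerate}
\item Let $\eta\in\widehat G_d$ and $I<k$. If $\Theta_j(\eta^\flat\nu_j)=0$ for $1\le j\le I$, then $v(\Theta_k(\eta))\ge I$.
\item The matrix $\bM_k(d,\chi)$ is congruent modulo $p$ to a matrix over $R$ of rank at most $\#\{\eta\in\widehat U_d:\Theta_0(\eta\chi^\flat\nu_0)\ne0\}$.
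\end{enumerate}
\end{theorem}

\subsection{Strategy of the proof}

A non-zero $\Theta_k(\eta)$ of conductor $d$ has complex size about $d^{1/2}$ and denominator $d^k$. By Theorem~\ref{T:local} it is divisible by a kind of Gauss sum, of size $d^{1/2}$ on average. It acquires a further factor $d$ for each weight in which its companions vanish. So if they vanish in the $k$ weights $0,\dots,k-1$, the product formula is only just satisfied. Any further gain contradicts it.

We start from a single non-zero value of weight $1$. Its companions of higher weight cannot all vanish, and they move as $v$ varies. Repeating this, we find many non-zero values in some bounded weight (Lemma~\ref{L:up}). We then descend to weight $0$, where $\Theta_0$ is a Heegner point (Lemma~\ref{L:down}). There we apply the product formula to a minor of $\bM_k$, so that nothing is lost if the non-zero values are sparse. The further gain comes from Theorem~\ref{T:aux} when $c$ has many prime factors, and from the complex places when it has few.

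\section{Proofs of the global results, I}\label{S:arch}

The cusp form $f$ is bounded in the hyperbolic metric. By Cauchy's estimate, $\theta_k(g)=O(1)$ under every complex embedding. For $d>1$ and faithful $\chi\in\widehat V_d$, put
\[
B_k(d,\chi):=\frac1{|U_d|\,|G_d|^{1/2}}\Big\langle\sum_{\eta\in\widehat U_d}|\Theta_k(\eta\chi)|\Big\rangle .
\]

\begin{lemma}\label{L:arch}
We have $\log B_k(d,\chi)\le O(\sqrt{\omega(d)})$. If $d\to\infty$ with $\omega(d)$ bounded, then $B_k(d,\chi)\to0$.
\end{lemma}

\begin{proof}
The character $\chi$ has at least $\varphi(|V_d|)/[L:\Q]$ conjugates over $L$. By \eqref{E:galois}, $B_k(d,\chi)$ is at most $O(|V_d|/\varphi(|V_d|))$ times the maximum, over complex embeddings, of
\[
B':=|G_d|^{-3/2}\sum_{\eta\in\widehat G_d}|\Theta_k(\eta)|.
\]
Parseval's identity gives $B'=O(1)$, which proves the first claim.

Let $Q$ be a product of distinct admissible primes $q=\alpha_q\bar\alpha_q$, with $\alpha_q\in\OO$ and $q\nmid d$. Put $\beta_q=a_q/(q+1)$. Let $S'$ be the curve obtained from $S$ by adding a cyclic subgroup of order $Q$. For $r\mid Q$, let $f_r$ be the pullback of $f$ under the map $S'\to S$ that divides by the subgroup of order $r$. Put $f'=\sum_{r\mid Q}f_r\prod_{q\mid r}(-\beta_q/2)$. With respect to probability measures, the inner product of $f_r$ and $f_{r'}$ is $\|f\|^2\prod\beta_q$, the product being over the $q$ that divide exactly one of $r,r'$. Therefore
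\[
\|f'\|^2=\|f\|^2\prod_{q\mid Q}\big(1-\tfrac34\beta_q^2\big).
\]

Lift each $x_g$ to $S'$ using the image of $\ker\prod\alpha_q$. With $\alpha_r=\prod_{q\mid r}\alpha_q$, the $k$-th Taylor coefficient of $f_r$ at this lift is $\psi(\alpha_r)^k\theta_k(\alpha_rg)$. So the $k$-th coefficients of $f'$ have Fourier transform $M(\eta)\Theta_k(\eta)$, where
\[
M(\eta)=\prod_{q\mid Q}\big(1-\tfrac12\beta_q\psi(\alpha_q)^k\eta(\alpha_q)^{-1}\big).
\]
The absolute value of the $k$-th coefficient of $f'$, in a unit disc coordinate, is a bounded continuous function on $S'(\C)$. Up to a constant it is that of the $(k-1)$-st Maass derivative of $f'$, so its mean square is a constant depending on $k$ times $\|f'\|^2$. Our lifts form a proportion at least $2^{-\omega(d)}$ of the images of one point under cyclic $d$-isogenies. These images equidistribute as $d\to\infty$ \cite{COU}. Hence, for fixed $Q$ and bounded $\omega(d)$,
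\[
\limsup|G_d|^{-2}\sum_\eta|M(\eta)\Theta_k(\eta)|^2\le C\prod_{q\mid Q}\big(1-\tfrac34\beta_q^2\big),
\]
with $C$ independent of $Q$.

A non-trivial monomial in the $\alpha_q^{\pm1}$ is irrational, so it is non-trivial in $G_d$ for large $d$. Thus $(\eta(\alpha_q))_q$ equidistributes in a product of circles, and the mean of $|M|^{-2}$ tends to $\prod(1-\beta_q^2/4)^{-1}$. By Cauchy--Schwarz,
\[
\limsup B'^2\le C\prod_{q\mid Q}\big(1-\tfrac12\beta_q^2\big).
\]
The available primes $q$ are those splitting completely in the ring class field of $\OO$. The sum of $\beta_q^2$ over them diverges, because the Rankin--Selberg square of the base change of $f$ to this solvable field has a pole. So the last product can be made arbitrarily small, even after omitting the boundedly many $q$ that divide $d$.
\end{proof}

\begin{lemma}\label{L:start}
Every large admissible $c$ has a divisor $d$ with $\log(c/d)=O(\sqrt{\omega(c)})$ and $n_1^*(d)\ge1$.
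\end{lemma}

\begin{proof}
Fix a complex embedding. Galois orbits of CM points equidistribute in $S(\C)$ \cite{Zhang}. So $\sum_{\eta\in\widehat G_c}|\Theta_1(\eta)|^2=|G_c|\sum_g|\theta_1(g)|^2\gg|G_c|^2$.

Let $\eta$ be a primitive character of $G_d$. We compare its sums $\Theta_1$ at the levels $dp^i$, $i\ge0$, with the sum at level $d$. If $p\mid d$, the Hecke relations show that the ratios have generating series $(1-a_pX+pX^2)^{-1}$, since the terms of level $d/p$ are killed by $\eta$. If $p\nmid d$, every isogeny of $p$-power degree factors uniquely as some $E\to E/E[\mathfrak a]$ followed by a quotient of the type used to define the $x_g$. The generating series is then
\[
(1-a_pX+pX^2)^{-1}\prod_{\mathfrak p\mid p}(1-[\mathfrak p]X^{\deg\mathfrak p}),
\]
where $[\mathfrak p]$ replaces $E$ by its Galois conjugate $E/E[\mathfrak p]$.

Put $b=c/d$, and let $\tau_0(b)$ be the number of divisors of $b$. The sum at level $c$ is thus a combination of the sums at level $d$ for conjugates of $E$, with coefficients of total size at most $4^{\omega(b)}\tau_0(b)\sqrt b$. If $n_1^*(d)=0$, all of the latter sums vanish. In any case, Parseval's identity at level $d$ shows that the characters of conductor $d$ contribute $O(|G_c|^2\,36^{\omega(b)}\tau_0(b)^2/b)$. Finally,
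\[
\sum_{b\mid c,\ b>y}\frac{36^{\omega(b)}\tau_0(b)^2}{b}\le y^{-1/2}\prod_{p\mid c}\big(1+O(p^{-1/2})\big)\le y^{-1/2}e^{O(\sqrt{\omega(c)})}.
\]
Take $\log y$ to be a large multiple of $\sqrt{\omega(c)}$. Then some $b\le y$ must contribute.
\end{proof}

\section{Proofs of the local results}\label{S:localproofs}

\subsection{Review of quasi-canonical lifts}

See \cite{Katz} for split $p$ and \cite{Gross} for inert $p$. Fix an admissible $p$, a place $v\mid p$ and $m\ge1$. Write $e=e_p$, $G=G_{p^m}$ and $h_i=ep^{i-1}$.

At $v$, the object $E$ is the canonical lift over $W$ of its reduction $\bar E$ with its $\OO$-action. We rescale $w$ so that it is defined over $W[1/p]$ and agrees to first order with an integral deformation parameter of $\bar E$. The scaling factor has bounded valuation and is a unit for large $p$. So this does not affect the statements to be proved.

The isogenies $E\to E/gC_{p^m}$ all reduce to the iterated Verschiebung $\bar E\to\bar E^{\phi^{-m}}$. Let $\cD=\Spf W[[t]]$ be the deformation space of $\bar E^{\phi^{-m}}$. The group $T_p$ acts on $\cD$ and fixes the lift $E^{\phi^{-m}}$. Since $p\nmid e$, we may choose $t$ so that it vanishes at this lift and $U_p$ acts on $t$ through a character. That character is $\psi^{\varepsilon_p^m}$.

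For $i\ge1$ the space $\cD$ contains $h_i$ quasi-canonical lifts of level $i$. They are permuted simply transitively by $G_{p^i}$, and they are the roots of an Eisenstein polynomial $\Pi_i\in W[t]$. Put $\Pi=\Pi_m$. Let $y_g(w)\in\C_p[[w]]$ be the value of $t$ on the quotient by $gC_{p^m}$ of the universal deformation of $E$. The $y_g(0)$ are the roots of $\Pi$. By transport of structure,
\begin{equation}\label{E:action}
\alpha\cdot y_g(w)=y_{\alpha g}(\psi(\alpha)w)\qquad(\alpha\in T_p).
\end{equation}
Let $t_0=y_1(0)$ and $H=W[1/p](t_0)$, and let $\mm=(t_0)$ be the maximal ideal of the integers of $H$. The Galois action on the groups $gC_{p^m}$ identifies $\Gal(H/W[1/p])$ with $G$, in such a way that $y_g=g(y_1)$.

The element $\gamma_i:=\gamma^{p^{i-1}}$ fixes the lifts of level at most $i$, and the linear coefficient of $\gamma_i^*t-t$ has valuation $i$. Hence
\begin{equation}\label{E:fixed}
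\gamma_i^*t-t=t\,\Pi_1\cdots\Pi_i\cdot(\text{a unit}).
\end{equation}
Take $i=m$, differentiate at $t_0$ and use \eqref{E:action}. This gives the valuation of the different of $H$:
\begin{equation}\label{E:different}
v(\Pi'(t_0))=m-\frac{1+h_1+\dots+h_{m-1}}{h_m}=m-O(1/p).
\end{equation}
The Kodaira--Spencer isomorphism identifies the cotangent line of the deformation space with the tensor product of the cotangent lines of the $p$-divisible group and its dual. It is compatible with isogenies, and the dual of our isogeny divides $p^m$. Therefore
\begin{equation}\label{E:KS}
v(y_1'(0))\ge-m .
\end{equation}

For a function $F$ on the open disc, let $\lambda_{j,\eta}(F)$ be the coefficient of $w^j$ in $\sum_{g\in G}\eta(g)F(y_g(w))$. By \eqref{E:action},
\begin{equation}\label{E:eigen}
\lambda_{j,\eta}(\alpha^*F)=\psi(\alpha)^j\eta(\alpha)^{-1}\lambda_{j,\eta}(F).
\end{equation}
Let $g'\in G_{d'}$ with $p\nmid d'$. Dividing by the image of $g'C_{d'}$ and applying $\Phi$ gives a morphism from $\cD$ to the N\'eron model of $A$. Subtracting its value at $t=0$ gives a point $Q_{g'}\in\widehat A(tW[[t]])$ of the formal group. Put $F_{g'}=\log_AQ_{g'}$. Then $dF_{g'}\in W[[t]]\,dt$, and
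\begin{equation}\label{E:lambda}
\theta_j(g',\eta)=\lambda_{j,\eta}(F_{g'})\qquad\text{for }(j,\eta)\ne(0,1).
\end{equation}

\subsection{Resolvents}

For $\beta\in H$ put $\res_\eta(\beta)=\sum_{g\in G}\eta(g)g(\beta)$.

\begin{lemma}\label{L:gauss}
If $m\ge2$ and $\eta$ is primitive, then $v(\res_\eta\beta)\ge v(\beta)+m/2-O(1/p)$.
\end{lemma}

\begin{proof}
Let $\rho(\eta,i)$ be the minimum of $v(\res_\eta\beta)$ on $\mm^i$. It is non-decreasing in $i$, and $\tilde\rho(\eta,i):=\rho(\eta,i)-i/h_m$ has period $h_m$. By \eqref{E:fixed}, $(\gamma-1)\mm^i\subset\mm^{i+e}$. So
\[
\rho(\eta,i+e)\le\rho(\eta,i)+v(\eta(\gamma)-1)=\rho(\eta,i)+\frac p{p-1}\cdot\frac e{h_m}.
\]
It follows that $\tilde\rho(\eta,i)$ varies by at most $2/(p-1)$ with $i$.

Multiplication by $p^{1/e}\in H$ shows that the set of values of $\tilde\rho(\eta,\cdot)$ does not depend on $\eta|_{U_p}$. Galois conjugation over $W$ shows that it does not depend on the primitive root of unity $\eta(\gamma)$. So $\eta$ and $\eta^{-1}$ have the same set of values. Now
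\[
\res_\eta(\beta)\res_{\eta^{-1}}(\beta')=\sum_g\eta(g)\Tr(g(\beta)\beta')
\]
is integral when $\beta$ is integral and $\beta'$ lies in the inverse different. By \eqref{E:different}, $2\tilde\rho\ge m-O(1/p)$.
\end{proof}

\subsection{Proofs of the reciprocity theorems}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Take $l=k$ for the first assertion and $l=J-1$ for the last. Let $\cR$ be the eigenspace of $W[[t]]/\Pi^{l+1}$ on which $U_p$ acts by $\psi^k\eta^{-1}$. It is spanned by the $t^i$ with $i$ in one class $a\bmod e$, where $0\le a<e$. If $m=1$ and $\eta$ is not exceptional, then $2J<a<e-2J$.

The $\lambda_{j,\eta'}$ with $j\le l$ and $\eta'=\eta\psi^{j-k}$ on $U_p$ form a basis of the dual of $\cR\otimes\C_p$; here we allow imprimitive $\eta'$. By \eqref{E:eigen} they are eigenvectors for $\gamma$. Their eigenvalues $X_{j,\eta'}$ are the distinct roots of
\[
Z(X):=\prod_{j=0}^l\big(X^{p^{m-1}}-u^{jp^{m-1}}\big).
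\]

\emph{Step 1: denominators.} We find $\Lambda\in\Z[X]$ such that the projection of every $\Lambda(\gamma)F_{g'}$ to $\cR[1/p]$ lies in $\cR$. It will satisfy $v(\Lambda(X_{k,\eta}))=O(1/p)$, or $1+O(1/p)$ if $\eta$ is exceptional.

Let $m=1$. The coefficient of $t^{a+ie}$ in $F_{g'}$ has denominator dividing $a+ie$, and $t^{a+ie}\in p^{\max(0,i-J+1)}\cR$. If $p$ is large and $\eta$ is not exceptional, then $p\mid a+ie$ forces $i\ge2J-1$, so $\Lambda=1$ works. If $p$ is large and $\eta$ is exceptional, then $\Lambda=p$ works. For the remaining $p$ take a bounded power of $p$.

Let $m\ge2$. By \eqref{E:fixed}, the operator $\gamma_{m-1}-1$ on $\widehat A(tW[[t]])$ raises the $t$-adic order modulo $p$ by at least $h_{m-1}$. So the parameter $Q$ of $(\gamma_{m-1}-1)^JQ_{g'}$ satisfies $Q^p\in(p,t^{Jh_m})=(p,\Pi^J)$. Then every $Q^i/i$ is integral modulo $\Pi^J$, and so is $\log_AQ$. Take $\Lambda=(X^{p^{m-2}}-1)^J$. Its value at $X_{k,\eta}$ has valuation $J/(p-1)$.

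\emph{Step 2: interpolation.} Let $(l,\xi)$ be the companion with $\xi(\gamma)=\eta(\gamma)$. Taking the coefficient of $w^l$ in $F(y_1(w))$ identifies $(\Pi^l)/(\Pi^{l+1})$ with the fractional ideal $\mathfrak b=(\Pi'(t_0)y_1'(0))^l$ of $H$, and it turns $\lambda_{l,\xi}$ into $\res_\xi$. By the normal basis theorem, $\lambda_{l,\xi}(\Pi^l\cR)=\varrho\,W[\xi]$ for some $\varrho\ne0$.

Let $\partial$ generate the different of $W[\xi]/W$. The linear form $\Tr_{W[\xi]/W}(\lambda_{l,\xi}/\varrho\partial)$ maps $\Pi^l\cR$ to $W$. Since $\cR/\Pi^l\cR$ is free, it extends to $\mu\colon\cR\to W$. Write $\mu=\sum b_{j,\eta'}\lambda_{j,\eta'}$. Restriction to $\Pi^l\cR$ shows that $b_{l,\xi}=1/\varrho\partial$. For $F\in\cR$ define
\[
\cL_F(X):=\mu\Big(\frac{Z(X)-Z(\gamma)}{X-\gamma}F\Big)\in W[X].
\]
Then $\cL_F(X_{j,\eta'})=\kappa'_{j,\eta'}\lambda_{j,\eta'}(F)$, where $\kappa'_{j,\eta'}=Z'(X_{j,\eta'})b_{j,\eta'}$. We have $v(Z'(X_{l,\xi}))=m-1+ml+v(l!)$ and $v(\partial)=m-1-O(1/p)$. Hence
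\[
v(\kappa'_{l,\xi})=ml-v(\varrho)+O(1/p).
\]
Apply this to the projection of $\Lambda(\gamma)F_{g'}$. By \eqref{E:lambda} we obtain \eqref{E:interp}, with $\kappa_{j,\eta'}=\Lambda(X_{j,\eta'})\kappa'_{j,\eta'}$.

\emph{Step 3: the case $l=k$.} By \eqref{E:different} and \eqref{E:KS}, $v(\mathfrak b)\ge-O(1/p)$, and $v(\mathfrak b)\ge-k/e$ if $m=1$. If $m\ge2$, Lemma~\ref{L:gauss} gives $v(\varrho)\ge m/2-O(1/p)$. Let $m=1$ and $\eta=\psi^{-\varepsilon_pb}$. Then $\res_\eta(t_0^i)=0$ unless $i\equiv b\bmod e$, so $v(\varrho)\equiv b/e\bmod1$. If $\eta$ is not exceptional, then $b<e-k$, so $v(\varrho)\ge b/e$. If $\eta$ is exceptional, use $v(\varrho)\ge-k/e$. This proves the stated bounds.

\emph{Step 4: the case $l=J-1$.} Now $p$ is large and $\eta$ is not exceptional. The operator $\nabla=\prod_{j<l}(\gamma_m-u^{jp^{m-1}})$ maps $\cR$ into $\Pi^l\cR$, which has rank $p^{m-1}$. Put $h=h_1+\dots+h_m$; it is prime to $p$. By \eqref{E:fixed}, the order of $\nabla t^i$ modulo $p$ is exactly $i+lh$, unless $p$ divides $i(i+h)\cdots(i+(l-1)h)$. Count the $i\equiv a\bmod e$ with $i+lh<(l+1)h_m$. This shows that the cokernel of $\nabla\colon\cR\to\Pi^l\cR$ modulo $p$ has dimension $O(p^{m-2})$ if $m\ge2$, and is zero if $m=1$.

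For $m\ge2$ the ring $W[\xi]/p$ has dimension $(p-1)p^{m-2}$. So in both cases the ideal $\varrho^{-1}\lambda_{l,\xi}(\nabla\cR)$ of $W[\xi]$ has valuation $O(1/p)$. Also $\cL_F(X_{l,\xi})$ is a unit times $p^{m-1}\lambda_{l,\xi}(\nabla F)/\varrho\partial$. Hence there is $F_0\in\cR$ with $v(\cL_{F_0}(X_{l,\xi}))=O(1/p)<1$. Since $X_{k,\eta}\equiv X_{l,\xi}\bmod p$,
\[
v(\kappa'_{k,\eta})+v(\lambda_{k,\eta}(F_0))=v(\cL_{F_0}(X_{k,\eta}))=O(1/p).
\]
The case $l=k$, applied to $F_0$, gives $v(\lambda_{k,\eta}(F_0))\ge s_v(\eta)-mk-O(1/p)$. The bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:integral}]
A fixed multiple of $f$ extends to the integral moduli stack. An isogeny of degree prime to $pN$ identifies the deformation rings of the reductions of its source and target. So the pullbacks of $f$ all lie in one finitely generated module over the deformation ring of $\bar E$. That ring has bounded image in $\C_p[w]/w^{J}$, and integral image for large $p$. These data depend only on $v|_L$.
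\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:aux}]
Take $m=1$ and $d'=d$ above, and let $b(g)\in W$ be the coefficient of $t^k$ in $F_g$. Conjugation by $\phi$ carries $\cD$ to the deformation space of $\bar E$, and the Verschiebung image of $gC_d$ back to $gC_d$. It preserves $\Phi$, which is defined over $\Q$. By $U_p$-equivariance, the conjugate of $t$ is a unit times $w$ modulo $w^{e+1}$. So $\theta_k(g)$ equals $\phi(b(g))$ times a unit independent of $g$.

(1) Let $F$ be the part of $\sum_g\eta^\flat(g)F_g$ involving the exponents $\equiv k\bmod e$. By \eqref{E:eigen} and \eqref{E:lambda}, the hypothesis says that $dF$ vanishes to order at least $I$ at each root of $\Pi$. So $\Pi^I$ divides $t^{1-k}dF/dt$ in $R[[t]]$. Now set $t=0$.

(2) Let $\Gamma$ be the group generated by the differences $\Phi(x_{g\alpha})-\Phi(x_{g\alpha'})$, with $g\in G_d$ and $\alpha,\alpha'\in U_p$. The group $G_{dp}$ acts on $\Gamma$ through Galois automorphisms. A fixed admissible inert prime $q$ has residue field $\F_{q^2}$ in every ring class field. Reducing modulo $q$ shows that $\Gamma$ has no $p$-torsion for large $p$.

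Since $\nu_0\ne1$ and $\chi^\flat$ has order prime to $p$, the element
\[
P=\sum_{g\in V_d,\ \alpha\in U_p}\Phi(x_{g\alpha})\otimes\chi^\flat(g)\nu_0(\alpha)
\]
lies in $\Gamma\otimes W$. The module $W[U_d]P$ is free over $W$, and its rank $r$ is the number in the statement.

We have $\Gamma\subset\widehat A(\mm)$. For large $p$, the logarithm truncated in degree $k$ is a homomorphism $\widehat A(\mm)\to\mm/\mm^{k+1}$, and the target has basis $t_0,\dots,t_0^k$ over $\overline\F_p$. Its last coordinate gives a $W$-linear map $\Gamma\otimes W\to\overline\F_p$. For $g_1\in U_d$ this map sends $g_1P$ to $e\sum_{g\in V_d}\chi^\flat(g)b(g_1g)$. So the translates of this function of $g_1$ span a space of dimension at most $r$ modulo $p$. Applying $\phi$ gives the claim.
\end{proof}

\section{Proofs of the global results, II}\label{S:final}

\subsection{Lowering the weight}

\begin{lemma}\label{L:average}
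Let $\eta\in\widehat U_p=\widehat G_p$. If $\eta\ne1$, it is exceptional for a proportion $O(p^{-2/3})$ of the places $v\mid p$. In all cases
\[
\langle s_v(\eta)\rangle\ge\tfrac12-C_0(\ord\eta)^{-1/2}-O(p^{-2/3}),
\]
where $C_0$ depends only on $K$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{E:freq}. The second is trivial for $\eta=1$. Let $q=\ord\eta>1$ and write $\eta=\psi_v^{-\varepsilon_pb}$. As $v$ runs through an orbit of $\Gal(\Qbar/K)$, the number $b/e_p$ is uniformly distributed among the fractions $i/q$, with $i$ in a coset of the image of $\Gal(\Qbar/K)$ in $(\Z/q\Z)^\times$. This image contains all units congruent to $1$ modulo $\gcd(q,\disc K)$. By M\"obius inversion, the mean of these fractions is $1/2+O_K(2^{\omega(q)}/\varphi(q))$.
\end{proof}

\begin{lemma}\label{L:down}
There is a constant $C_1$ with the following property. Let $d>1$ be admissible, with $n:=n_k(d)>0$. Choose a faithful $\chi$ for which $\Sigma=\{\eta\in\widehat U_d:\Theta_k(\eta\chi)\ne0\}$ has $n$ elements, and put
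\[
Y=\frac1n\sum_{\eta\in\Sigma}\ \sum_{p\,\|\,d}\frac{\log p}{(\ord\eta|_{U_p})^{1/2}} .
\]
Let $b$ be admissible and prime to $d$, and suppose that $n_0(dp)\le n\varphi(e_p)/C_1$ for all $p\mid b$. Then
\[
\tfrac12\log\rad b\le\log B_k(d,\chi)+\log d\sum_{j<k}\frac{n_j(d)}n+C_0Y+O(\sqrt{\omega(d)}).
\]
\end{lemma}

\begin{proof}
The matrix $\bM=\bM_k(d,\chi)$ has rank $n$. Choose a set of $n$ elements $g\in U_d$ with $\det(\eta(g))_{\eta\in\Sigma,g}\ne0$. By Fourier inversion, the corresponding principal minor of $\bM$ is
\[
\Delta=|U_d|^{-n}\det(\eta(g))\det(\eta(g)^{-1})\prod_{\eta\in\Sigma}\Theta_k(\eta\chi)\ne0 .
\]
We apply \eqref{E:product} to $\Delta$.

At a complex place, Hadamard's inequality and the inequality of the means give $|\Delta|^{1/n}\le|U_d|^{-1}\sum_\eta|\Theta_k(\eta\chi)|$. Hence
\[
\tfrac1n\langle\log|\Delta|\rangle\le\log B_k(d,\chi)+\tfrac12\log d+O(\sqrt{\omega(d)}).
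\]

Let $p^m\,\|\,d$ and $v\mid p$. The Fourier transform on $U_p$ is invertible over $R$. It makes $\bM$ block diagonal, with one block for each character of $U_p$. So it suffices to bound products of minors of the blocks, each minor having size equal to the rank of its block.

Consider one block, of rank $n'$. Together with $\chi$ it determines a character $\eta_p$ of $G_{p^m}$. By Theorem~\ref{T:local}, $\kappa_{k,\eta_p}$ times the block is the value at $X_{k,\eta_p}$ of a matrix over $R[X]$. The value of this matrix at a companion point $X_{j,\eta'}$ is a multiple of the analogous block of weight $j$. If that block has rank $n''$, then every $n'\times n'$ minor of the polynomial matrix vanishes to order at least $n'-n''$ at $X_{j,\eta'}$. For fixed $j$ and $\eta'(\gamma)$, the ranks $n''$ of all the blocks add up to at most $n_j(d)$. Using \eqref{E:dist}, we get
\[
v(\Delta)\ge\sum_{\eta\in\Sigma}\big(s_v(\eta_p)-mk-O(1/p)\big)+\Big(m-\frac1{p-1}\Big)\sum_{j<k}\big(n-n_j(d)\big).
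\]
The pair $(0,1)$ is missing only from an exceptional block, and the improved bound in Theorem~\ref{T:local} makes up for it there. By Lemma~\ref{L:average}, the primes dividing $d$ contribute at least
\[
n\Big(\tfrac12\log d-\log d\sum_{j<k}\frac{n_j(d)}n-C_0Y-O(\sqrt{\omega(d)})\Big)
\]
to the left side of \eqref{E:product}.

For large $p\mid b$, the rank in Theorem~\ref{T:aux}(2) has mean $O(n_0(dp)/\varphi(e_p))$. This follows from \eqref{E:freq}, since $\chi^\flat=\chi^{1/p}$ does not depend on $v$. For suitable $C_1$ we get $\langle v(\Delta)\rangle\ge n/2$. The remaining primes contribute at least $-O(n)$, by Lemma~\ref{L:integral}.
\end{proof}

\subsection{Non-vanishing in bounded weight}

\begin{lemma}\label{L:up}
Let $0<\delta<1/100$, and let $J\ge200\delta^{-6}$ be a multiple of $8$. For every large admissible $c$ there are $d\mid c$ and $1\le k<J$ with
\[
d\ge c^{1-2\delta},\qquad n_k(d)\ge|U_d|\,c^{-5\delta}.
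\]
Suppose that $c$ has no unitary divisor that is at most $c^\delta$ and has radical at least $c^{\delta^2/2}$. Then we may also require that $d$ divide a unitary divisor $c'$ of $c$ with $\log(c'/d)=O(\sqrt{\omega(c)})$.
\end{lemma}

\begin{proof}
Call a prime $p\mid c$ \emph{low} if its exponent in $c$ is at most $1/\delta$. Let $P\le c$ be the largest integer such that the product $b_0$ of the low primes less than $P$ is at most $c^{\delta^2}$. Then $P\to\infty$ with $c$, and $b_0\ge c^{\delta^2}/P$ if $P<c$. Let $c'\ge c^{1-\delta}$ be the largest divisor of $c$ prime to $b_0$. Let $d_0\mid c'$ be given by Lemma~\ref{L:start}.

Put $\tau=\delta^4\log P$. Choose $1\le k<J$ and $b\mid b_0$ maximizing
\[
\Psi(k,b):=\log\frac{n_k^*(d_0b)}{|U_{d_0b}|}-\tau k-\tfrac14\tau J\omega(b).
\]
Since $\Psi(1,1)\ge-2\log c$, we have $\tau k\le2\log c$ and $\tau J\omega(b)\le8\log c$. Thus $b\le P^{\omega(b)}\le c^{\delta^2/25}$. If $b>1$ or $k\ge J/2$, then $P\le c^{\delta^2/25}$, and so
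\begin{equation}\label{E:reserve}
b_0/b\ge c^{\delta^2/2}.
\end{equation}
In particular $b=1$ under the last hypothesis of the lemma, as one sees from the unitary divisor $c/c'$.

Put $d=d_0b$ and $n=n_k^*(d)$. It remains to show that $n\ge|U_d|c^{-5\delta}$. Fix $\chi$ and a set $\Sigma$ of $n$ characters $\eta\in\widehat U_d$ such that $\eta\chi$ is primitive and $\Theta_k(\eta\chi)\ne0$. We apply \eqref{E:product} to $\Theta_k(\eta\chi)$ and average over $\Sigma$. The right side is at most $(1+o(1))\log c$.

Let $p^m\,\|\,d$. Sum \eqref{E:interp} against the prime-to-$p$ component of $\eta\chi$. This shows that $v(\Theta_k(\eta\chi))$ is at least $-1-mk-O(1/p)$, plus a term $v(X_{k,\eta_p}-X_{j,\eta'})$ for each companion in \eqref{E:interp} at which $\Theta_j$ vanishes. For $1\le j<k$, maximality gives $n_j^*(d)\le e^{-\tau}n$. Companions are primitive unless $\eta_p$ is exceptional. By \eqref{E:dist} and Lemma~\ref{L:average}, using only these weights gives a mean valuation of at least
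\[
-1-m-O(p^{-2/3}+me^{-\tau}).
\]
After summing over $p$, this is a contribution of at least $-(2+o(1))\log c$. In view of Lemma~\ref{L:integral}, we conclude that
\begin{equation}\label{E:budget}
\text{the weights $j>k$ and the large primes $p\nmid d$ contribute at most $(3+o(1))\log c$.}
\end{equation}

Suppose that $k\ge J/2$. For $p\mid b_0/b$ and $1\le j\le J/8$, the inequality $\Psi(j,bp)\le\Psi(k,b)$ gives $n_j^*(dp)\le e^{-\tau}e_pn$. Moreover $e^{-\tau}e_p/\varphi(e_p)=o(1)$, because $p<P$. Let $p$ be large. By \eqref{E:freq}, the hypothesis of Theorem~\ref{T:aux}(1) holds with $I=J/8$ for all but a proportion $o(1)$ of the pairs $(\eta\chi,v)$. By \eqref{E:reserve} these primes contribute at least $(J\delta^2/16-o(1))\log c$. This contradicts \eqref{E:budget}. So $k<J/2$.

Suppose now that $n<|U_d|c^{-5\delta}$. For $\eta\in\Sigma$, let $N_p(\eta)$ be the number of elements of $\Sigma$ that agree with $\eta$ on $U_q$ for all $q\ne p$. The mean of $\log N_p$ is the entropy of the $p$-th component of a random element of $\Sigma$, conditional on the other components. By the chain rule, these means add up to at most $\log n$. Hence the means of $\log(e_p/N_p)$ add up to at least $5\delta\log c$.

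The primes $p<P$ dividing $d$ either divide $b$ or are not low, so their product is at most $c^{\delta+\delta^2}$. For $p\ge P$, call $\eta$ \emph{thin at $p$} if $N_p(\eta)\le p^{1-\delta}$, and let $\pi_p$ be the proportion of such $\eta$ in $\Sigma$. It follows that
\[
\sum_{p\mid d,\ p\ge P}\pi_p\log p\ge2\delta\log c .
\]
Let $I=\lceil4/\delta\rceil$ and $k<j\le k+I$. Maximality gives $n_j^*(d)\le e^{\tau I}n\le P^{\delta/2}n$. Let $p\ge P$. A given character can equal $\eta\psi_v^{j-k}$ for at most $p^{1-\delta}$ thin $\eta$, and for each of them this happens with frequency $O(1/\varphi(e_p))$. So the pairs $(\eta,v)$ for which $\eta$ is thin, $\eta_p$ is not exceptional and $\Theta_j(\eta\psi_v^{j-k}\chi)\ne0$ have proportion
\[
O\big(P^{\delta/2}p^{1-\delta}/\varphi(e_p)\big)=o(1).
\]
By the last assertion of Theorem~\ref{T:local}, each of these companions that vanishes adds at least $1$ to the valuation. The total contribution is at least $I(2\delta-o(1))\log c$. This again contradicts \eqref{E:budget}.
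\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $0<\epsilon<1/10$. Suppose that there is a sequence of admissible $c\to\infty$ with $r(d)<c^{1-3\epsilon}$ for all $d\mid c$. After passing to a subsequence, we are in one of three cases.
\begin{enumerate}
\item[(A)] There are $\epsilon_1>0$ and unitary divisors $b\le c^\epsilon$ with $\rad b\ge c^{\epsilon_1}$.
\item[(B)] Every unitary divisor up to $c^\epsilon$ has radical $c^{o(1)}$, and $\omega(c)\to\infty$.
\item[(C)] Every unitary divisor up to $c^\epsilon$ has radical $c^{o(1)}$, and $\omega(c)$ is bounded.
\end{enumerate}
In case (A), put $c_1=c/b$ and choose $\delta\le\epsilon/20$ with $9C_0\delta<\epsilon_1/4$. In case (B), let $b\le c^\epsilon$ be the product of the $\lfloor\epsilon\omega(c)\rfloor$ smallest prime powers exactly dividing $c$. In case (C), let $b=1$. In cases (B) and (C), the product $b'$ of the primes $p\,\|\,c$ with $p\le c^\epsilon$ is $c^{o(1)}$. There we put $c_1=c/\operatorname{lcm}(b,b')$ and $\delta=\epsilon/20$.

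Apply Lemma~\ref{L:up} to $c_1$ to obtain $J$ and $d$. Let $k\ge0$ be minimal with
\[
n_k(d)\ge|U_d|\,c^{-5\delta}(\log c)^{k-J}.
\]
Then $k<J$, we have $n:=n_k(d)\ge|U_d|c^{-6\delta}$, and $n_j(d)\le n/\log c$ for $j<k$. Also $\varphi(|V_d|)n\ge c^{1-2\epsilon}$. By \eqref{E:rank} and our assumption, $k\ge1$ and $n_0(dp)\le n/C_1$ for all $p\mid b$. So Lemma~\ref{L:down} gives
\begin{equation}\label{E:last}
\tfrac12\log\rad b\le\log B_k(d,\chi)+C_0Y+O(\sqrt{\omega(c)}).
\end{equation}

Consider case (A). For $\eta\in\widehat U_d$, form the product of the primes $p\,\|\,d$ at which $\eta$ has order at most $\delta^{-2}$. This product exceeds $c^{7\delta}$ for at most $(4\delta^{-4})^{\omega(d)}c^{-7\delta}|U_d|=o(n)$ characters. Hence $Y\le9\delta\log c$. By Lemma~\ref{L:arch}, this contradicts \eqref{E:last}.

In cases (B) and (C) the last assertion of Lemma~\ref{L:up} applies. So the primes $p\,\|\,d$ exceed $c^\epsilon$, apart from some whose logarithms add up to $O(\sqrt{\omega(c)})$. For $p>c^\epsilon$, at most $2p^{-1/2}|U_d|\le2c^{-\epsilon/5}n$ characters have order at most $p^{1/4}$ on $U_p$. Hence $Y=O(\sqrt{\omega(c)})$.

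In case (B), the left side of \eqref{E:last} is at least $\lfloor\epsilon\omega(c)\rfloor/2$, while the right side is at most $O(\sqrt{\omega(c)})$. In case (C), the left side is $0$, while the right side tends to $-\infty$ by Lemma~\ref{L:arch}. Both are impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:linear}]
Apply Theorem~\ref{T:main} with $\epsilon/2$. Consider the orthogonal projector of $\C[G_d]$ whose kernel is the space of relations among the $\Phi(x_g)$. It commutes with $G_d$, so its diagonal entries all equal $r(d)/|G_d|\ge c^{-\epsilon}$. A principal submatrix of size $h$ has trace at least $hc^{-\epsilon}$ and eigenvalues in $[0,1]$. So its rank is at least $hc^{-\epsilon}$, and this is the rank of the corresponding $h$ points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:L}]
By modularity and the Jacquet--Langlands correspondence there is a non-constant $\Phi\colon S\to A$ over $\Q$. The hypothesis on $K$ provides a CM point with $\OO=\OO_K$. For $d\mid c$ and $g\in G_d$, the point $x_g$ is defined over $K[c]$. So Theorem~\ref{T:main} gives the lower bound in (1).

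For the upper bound, put $F=K[c](A[2])$ and let $h_F$ be its class number. A $2$-descent and the standard bound for $h_F$ give
\[
\rank A(F)\ll[F:\Q]+\log h_F\ll[F:\Q]+\log|\disc F|\ll[F:\Q]\log c .
\]

The conjugates over $K$ of $\Phi(x_g)$ span a representation of $\Gal(K[c]/K)$ in which each character occurs at most once. So $c^{1+o(1)}$ of the $\chi$-components of this point are non-zero. For non-trivial $\chi$, the Gross--Zagier formula of \cite{YZZ} expresses the height of the $\chi$-component as a multiple of $L'(A/K,\chi,1)$. As the root number is $-1$, this proves (2). For non-CM $A$, a non-zero $\chi$-component spans the $\chi$-eigenspace of $A(K[c])\otimes\C$, by \cite{BD,Nekovar}. This proves (3).
\end{proof}

\end{document}
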